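\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\emb}[2]{\mathrm{Emb}(\R^{#2},\R^{#1})}
\newcommand{\knots}{\mathrm{Emb}(\R,\R^{n})}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{4-loop graphs and orientation reversal for embedding spaces}
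\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will show that chord diagrams are not reversible over the integers. For every odd prime $p$ we construct weight systems with values in $\F_p$ that distinguish a chord diagram from its reverse. They come from the Lie algebra of divergence-free vector fields on a finite 3-torus, evaluated on 4-loop graphs with an odd number of legs. It follows that either rational finite type invariants detect the orientation of some knot, or the groups of chord diagrams have torsion of every odd prime order. It also follows that, for large odd $n$, reversal acts nontrivially on the homology classes of $\knots$ obtained by resolving crossings. Finally we find torsion of every odd prime order in the groups of 3-loop graphs.
\end{abstract}
\maketitle

\section{Introduction}

Let $\emb{n}{j}$ denote the space of \emph{long embeddings}, that is, smooth embeddings equal to the standard linear one off a compact set. For $j=1$ its points are \emph{long knots}. Much of what is known about the homology of this space is expressed by graphs. In this paper we will show that a long-conjectured symmetry of these graphs fails over the integers.

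Sakai and Watanabe \cite{SW} obtained cohomology classes of $\emb{n}{j}$ from a vector space of 1-loop graphs of order $k$. For odd $n$ and $j$ they proved that this space is a line if $k$ is even, and that a reflection of the wheel kills it if $k$ is odd \cite[Proposition 1.2]{SW}. They also proposed to pass to more loops. For $g$ loops the corresponding object is the group $\calB^g_h$ of connected uni-trivalent graphs with first Betti number $g$ and $h$ legs, modulo the AS and IHX relations. For odd $n$ and $j$, the space $\calB^g_h\otimes\Q$ is the part of lowest degree of the hairy graph homology with $g$ loops and $h$ hairs. This homology computes the rational homotopy groups of long embeddings modulo immersions when $n-j\ge3$ \cite{AT,FTW}. Cycles with several loops in codimension two are constructed in \cite{Y,I}. In these terms the parity statement of \cite{SW} reads $\calB^1_h\otimes\Q=0$ for odd $h$.

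Whether this persists for all $g$ is an old problem, better known in its form for classical knots. Let $\calA_N$ be the abelian group of chord diagrams with $N$ chords, modulo the four-term and one-term relations. Let $D^*$ be the diagram $D$ read in the opposite direction. By theorems of Kontsevich \cite{Ko} and Bar-Natan \cite{BN}, the following are equivalent:
\begin{itemize}
\item $\calB^g_h\otimes\Q=0$ for all $g$ and all odd $h$;
\item $D=D^*$ in $\calA_N\otimes\Q$ for all $N$ and $D$;
\item no rational finite type invariant distinguishes a knot from its reverse.
\end{itemize}
The first statement is known for $g\le3$ \cite{MO} and the second for $N\le12$ \cite{Kn}. Complex semisimple Lie algebras give no counterexample, because of the Chevalley involution \cite{BN,Ku}. Orientation can be detected for two-component string links \cite{DK}. For knots, we know of no earlier example, with any coefficients, of a chord diagram that differs from its reverse. Our main result provides such examples.

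\begin{Thm}[\S\ref{ss:main}]\label{thm:main}
Let $p$ be an odd prime and let $N\ge4p^3+6$. There are a chord diagram $D$ with $N$ chords and a homomorphism $w:\calA_N\to\F_p$ such that
\[
 w(D)\ne w(D^*).
\]
In particular $D\ne D^*$ in $\calA_N$. Moreover, there is a constant $\gamma>0$ such that the space $\{x\in\calA_N\otimes\F_p\mid x^*=-x\}$ has dimension at least $\exp(\gamma\sqrt N)$ for all large $N$.
\end{Thm}

Among the conjectures recorded in \cite[\S2]{Oh} are the following three: finite type invariants do not detect orientation; the groups of chord diagrams are torsion free; and, as proposed by X.-S.~Lin, every weight system over any ring comes from a finite type invariant. Theorem~\ref{thm:main} shows that the first is incompatible with each of the other two.

\begin{Cor}[\S\ref{ss:knots}]\label{cor:knots}
Let $p$ be an odd prime and let $N\ge4p^3+6$.
\begin{enumerate}
\item Either a $\Q$-valued invariant of order at most $N$ distinguishes some knot from its reverse, or $\calA_N$ has an element of order $p$.
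\item Either an $\F_p$-valued invariant of order at most $N$ distinguishes some knot from its reverse, or some weight system $\calA_N\to\F_p$ does not come from a knot invariant.
\end{enumerate}
\end{Cor}

In high dimensions there is no such alternative. Resolving the double points of a singular knot with chord diagram $D$ gives a cycle $c(D)$ of $\knots$ \cite{CCL}. It is the prototype of the cycles used in \cite{SW}.

\begin{Cor}[\S\ref{ss:cycles}]\label{cor:emb}
Let $p$ be an odd prime, $N\ge4p^3+6$, and let $n\ge N+3$ be odd. For some chord diagram $D$ with $N$ chords, the cycle $c(D)$ and its image under reversal of long knots represent different classes in $H_{N(n-3)}(\knots;\F_p)$.
\end{Cor}

We also determine the number of loops at which the parity statement of \cite{SW} first fails over $\Z[\frac12]$.

\begin{Prop}[\S\ref{sec:B}]\label{prop:B}
If $h$ is odd and $g\le2$, then $\calB^g_h\otimes\Z[\frac12]=0$. For every odd prime $p$, the group $\calB^3_h$ has an element of order $p$ for infinitely many odd $h$.
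\end{Prop}

The earlier torsion known to us in related groups is the 2-torsion of Dogolazky and Kneissler for two strands (see \cite[\S2]{Oh}), and the 2- and 3-torsion found in the study of homology cylinders (see \cite{NSS}).

The proof of Theorem~\ref{thm:main} has three steps.
\begin{enumerate}
\item Graphs cannot be symmetrized along the knot in characteristic $p$, so a weight system on the groups $\calB^g_h$ need not give one on $\calA_N$. We avoid this difficulty by using a Lie algebra and leading terms in its enveloping algebra (\S\ref{sec:graphs}).
\item We take the divergence-free vector fields on a finite 3-torus, with the helicity form. Inversion of the torus changes the sign of this form, so it cannot play the role of a Chevalley involution. The weight of a graph becomes a finite sum, over flows on the graph, of a polynomial whose degree is the number of edges (\S\ref{sec:lie}).
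\item The triangular prism has nine edges, so its polynomial is odd. We show that it is nonzero by computing two traces. Fourier analysis over $\F_{p^3}$ then gives a nonzero graph with an odd number of legs (\S\ref{sec:nontrivial}).
\end{enumerate}
The Lie algebra is not new. It is of Cartan type $S$, the invariant forms of such algebras are studied in \cite{Fa}, and the helicity form goes back to \cite{Ar}. Its Feynman rules are the vector field part of those of Kodaira--Spencer theory \cite{BCOV}. As far as we know, it has not been applied to this problem before.

We do not settle the orientation problem for knot invariants, since we cannot decide which alternative of Corollary~\ref{cor:knots} holds. The next question is whether the weight systems constructed here come from knot invariants. Either answer would disprove one of the three conjectures above. The prime $2$, and analogues of Corollary~\ref{cor:emb} for $j\ge3$, are not treated.

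\section{Graphs and weight systems}\label{sec:graphs}

Throughout, $p$ is an odd prime, $q=p^3$, and $k$ is an algebraic closure of $\F_p$.

\subsection{Graphs}

\begin{Def}
A \emph{graph} is a finite graph whose vertices are univalent or trivalent, with a cyclic order of the half-edges at each trivalent vertex. The univalent vertices are its \emph{legs}. Its \emph{order} is half the number of all its vertices. A \emph{$g$-loop graph} is a connected graph with first Betti number $g$. The abelian group $\calB^g_h$ is generated by the $g$-loop graphs with $h$ legs, subject to the AS and IHX relations.\qed
\end{Def}

\begin{Def}
A \emph{chord diagram} of order $N$ is a division of $2N$ points of an oriented line into pairs, up to isotopy. The abelian group $\calA_N$ is generated by these diagrams. It is subject to the four-term relation and to the one-term relation, which kills a diagram containing a chord with adjacent endpoints. A \emph{weight system} is a homomorphism defined on $\calA_N$.\qed
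\end{Def}

See \cite{BN,CDM} for these relations. Closing the line to a circle does not change $\calA_N$. Moreover $\calA_N$ is a direct summand of the group defined by the four-term relation alone, so torsion in $\calA_N$ gives torsion in that group too.

\subsection{Weight systems from Lie algebras}

Let $\g$ be a finite dimensional Lie algebra over $k$ with a nondegenerate invariant symmetric bilinear form. Let $(x_a)$ and $(x^a)$ be dual bases, and put
\[
 t=\sum_ax_a\otimes x^a,\qquad C=\sum_ax_ax^a\in U,
\]
where $U$ is the enveloping algebra of $\g$. The element $C$ is central. Let $S$ be the anti-automorphism of $U$ equal to $-1$ on $\g$.

Let $J$ be a graph with $h$ numbered legs. Place $t$ on each edge and the 3-form $\pair{[x,y]}{z}$ at each trivalent vertex, and contract. This gives a tensor $T_J\in\g^{\otimes h}$ and a polynomial
\[
 J(X)=\pair{T_J}{X^{\otimes h}}\qquad(X\in\g).
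\]
This polynomial is invariant under isometric automorphisms of $\g$ and multiplicative under disjoint union of graphs. For connected $J$ it is additive under orthogonal direct sums of Lie algebras.

For a chord diagram $D$, place $t$ on each chord and multiply the $2N$ factors in their order along the line. Call the result $W(D)\in U$, and extend $W$ linearly. The following facts are standard \cite{BN,CDM}, and their proofs involve no division.

\begin{Lem}\label{lem:standard}
\begin{enumerate}
\item $W$ induces a homomorphism $\calA_N\to U/CU$, and $W(D^*)=S(W(D))$.
\item Suppose that $J$ has order $N$ and that each of its components has a leg. Then there is an integral combination $[J]$ of chord diagrams of order $N$ such that $W([J])$ is the image of $T_J$ under multiplication $\g^{\otimes h}\to U$.
\end{enumerate}
\end{Lem}

\begin{proof}
The four-term relation follows from the invariance of $t$. A chord with adjacent endpoints contributes the central factor $C$. The formula for $D^*$ holds because the number of factors is even. For (2), attach the legs of $J$ to the line. Then remove the trivalent vertices one at a time by the STU relation, which is the identity $xy-yx=[x,y]$ in $U$.
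\end{proof}

\subsection{A criterion for irreversibility}

\begin{Prop}\label{prop:criterion}
Let $J_1,\dots,J_r$ be graphs of order $N$, all with the same odd number $h$ of legs, and with a leg on every component. Suppose that the functions $J_i(X)$ are linearly independent on the cone $\{X\in\g\mid\pair{X}{X}=0\}$. Then the elements $[J_i]-[J_i]^*$ are linearly independent in $\calA_N\otimes\F_p$.
\end{Prop}

\begin{proof}
Filter $U$ by the length of products. By the Poincar\'e--Birkhoff--Witt theorem, which holds over any field, the associated graded algebra is $\Sym(\g)$. We identify it with the polynomial functions on $\g$ by means of the form. It is an integral domain, and the leading term of $C$ is the nonzero polynomial $\pair{X}{X}$.

Suppose that $\sum_i\lambda_i([J_i]-[J_i]^*)=0$ with $\lambda_i\in\F_p$, and put $u=\sum_i\lambda_iW([J_i])$. This element has filtration at most $h$, and its term of degree $h$ is $\sum_i\lambda_iJ_i(X)$. Since $h$ is odd, the term of degree $h$ of $u-S(u)$ is $2\sum_i\lambda_iJ_i(X)$.

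By Lemma~\ref{lem:standard} we have $u-S(u)=Cv$ for some $v\in U$. As $\Sym(\g)$ is a domain, $v$ has filtration at most $h-2$. Hence $2\sum_i\lambda_iJ_i(X)$ is divisible by $\pair{X}{X}$ and vanishes on the cone. Therefore all $\lambda_i$ are zero.
\end{proof}

\section{Weight systems from vector fields on a finite torus}\label{sec:lie}

\subsection{The Lie algebra}

Let $\Lambda=\F_p^3\subset k^3$. We use the standard dot product and cross product on $k^3$. The group algebra $k[\Lambda]$ has the basis $(e^f)_{f\in\Lambda}$, and we think of it as the ring of functions on a finite 3-torus. For $u\in k^3$ and $f\in\Lambda$, let $ue^f$ be the derivation $e^m\mapsto(u\cdot m)e^{f+m}$ of $k[\Lambda]$. These derivations satisfy
\begin{equation}\label{eq:bracket}
 [ue^f,ve^{f'}]=\bigl((u\cdot f')v-(v\cdot f)u\bigr)e^{f+f'}.
\end{equation}
For $f\ne0$ put $L_f=\{ue^f\mid u\cdot f=0\}$, a space of dimension two, and let
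\[
 L=\bigoplus_{f\ne0}L_f.
\]
If $u\cdot f=v\cdot f'=0$, then the vector on the right of \eqref{eq:bracket} is orthogonal to $f+f'$, and it is zero when $f+f'=0$. Thus $L$ is a Lie algebra.

If $u$ and $v$ are orthogonal to $f\neq0$, then $u\times v$ is a multiple of $f$. Define a bilinear form on $L$ by
\[
 u\times v=\pair{ue^f}{ve^{-f}}\,f,\qquad \pair{L_f}{L_{f'}}=0\quad\text{if }f+f'\ne0.
\]
It is symmetric, since $v\times u=-u\times v$ and exchanging the arguments replaces $f$ by $-f$. It is nondegenerate, since $u\times v\ne0$ for independent $u$ and $v$.

\begin{Lem}\label{lem:det}
Let $f_1+f_2+f_3=0$ and $u_ie^{f_i}\in L_{f_i}$. Then
\[
 \pair{[u_1e^{f_1},u_2e^{f_2}]}{u_3e^{f_3}}=\det(u_1,u_2,u_3).
\]
In particular the form on $L$ is invariant.
\end{Lem}

\begin{proof}
Cramer's rule gives, for any vector $m$,
\[
 \det(u_1,u_2,u_3)\,m=(m\cdot u_1)\,u_2\times u_3+(m\cdot u_2)\,u_3\times u_1+(m\cdot u_3)\,u_1\times u_2.
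\]
Take $m=f_1+f_2=-f_3$. Then $m\cdot u_1=f_2\cdot u_1$, $m\cdot u_2=f_1\cdot u_2$ and $m\cdot u_3=0$. So the right hand side equals $\bigl((u_1\cdot f_2)u_2-(u_2\cdot f_1)u_1\bigr)\times u_3$. Now use \eqref{eq:bracket} and the definition of the form.
\end{proof}

Fix an isomorphism of additive groups $\zeta:\Lambda\to\F_q\subset k$. The operator $\delta$ that acts on $L_f$ by the scalar $\zeta(f)$ is a derivation of $L$, and it is skew for the form. We make it inner by the double extension of \cite{MR}.

\begin{Def}
Let $\g_p=k\delta\oplus L\oplus kc$, where $c$ is central and, for $x,y\in L$,
\[
 [\delta,x]=\delta(x),\qquad [x,y]=[x,y]_L+\pair{\delta(x)}{y}\,c.
\]
Extend the form by making $\delta$ and $c$ isotropic and orthogonal to $L$, with $\pair{\delta}{c}=1$.\qed
\end{Def}

Because $\delta$ is a skew derivation, $\pair{\delta(x)}{y}$ is an alternating, $\delta$-invariant 2-cocycle on $L$. Hence $\g_p$ is a Lie algebra, of dimension $2p^3$. Its form is nondegenerate and invariant, and its 3-form restricts to that of $L$.

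\subsection{Flows}

For $0\ne f\in\Lambda$ choose vectors $u,u'$ orthogonal to $f$ with $u\times u'=f$. The basis of $L_{-f}$ dual to $(ue^f,u'e^f)$ is $(u'e^{-f},-ue^{-f})$. So the component of $t$ in $L_f\otimes L_{-f}$ is given by
\begin{equation}\label{eq:tf}
 t(f)=u\otimes u'-u'\otimes u\in k^3\otimes k^3.
\end{equation}
The entries of $t(f)$ are $\sum_c\varepsilon_{abc}f_c$, where $\varepsilon$ is the alternating tensor. Thus $t(f)$ is linear in $f$, and $t(-f)$ is its transpose.

\begin{Def}
Let $\Gamma$ be a connected graph without legs. A \emph{flow} $f$ on $\Gamma$ assigns a weight in $\Lambda$ to each half-edge. The two weights on an edge must be opposite, and the three weights at a vertex must have sum zero. Choose one half of each edge $e$, and denote its weight by $f_e$.

Place $t(f_e)$ on each edge $e$, with its first factor on the chosen half, and place $\det$ at each vertex. Let $P_\Gamma(f)\in\F_p$ be the result of contracting these tensors.\qed
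\end{Def}

The flows form the group $H_1(\Gamma;\Lambda)$. By linearity of $t(f)$ we have $P_\Gamma(f)=0$ if some $f_e$ is zero, and
\begin{equation}\label{eq:parity}
 P_\Gamma(-f)=(-1)^{\#\{\text{edges of }\Gamma\}}P_\Gamma(f).
\end{equation}

For a family $\mathbf h=(h_e)$ of positive integers, let $\Gamma(\mathbf h)$ be the graph obtained by attaching $h_e$ legs along each edge $e$.

\begin{Prop}\label{prop:flows}
For every $\lambda\in k$,
\begin{equation}\label{eq:flows}
 \Gamma(\mathbf h)(\delta+\lambda c)=\pm\sum_{f\in H_1(\Gamma;\Lambda)}P_\Gamma(f)\prod_e\zeta(f_e)^{h_e},
\end{equation}
where the sign depends only on the cyclic orders at the feet of the legs.
\end{Prop}

\begin{proof}
Put $X=\delta+\lambda c$. The legs on an edge $e$ replace the tensor $t$ by $\pm((\ad X)^{h_e}\otimes1)\,t$. The operator $\ad X$ kills $\delta$ and $c$ and acts on $L_f$ by $\zeta(f)$. As $h_e\ge1$, the new tensor is the sum over $f\ne0$ of the components \eqref{eq:tf}, multiplied by $\pm\zeta(f)^{h_e}$. At a vertex of $\Gamma$ the 3-form vanishes unless the three weights have sum zero. In that case it is the determinant, by Lemma~\ref{lem:det}.
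\end{proof}

\section{Non-triviality of the odd part}\label{sec:nontrivial}

Let $\Pi$ be the triangular prism. It consists of two triangles whose corresponding vertices are joined by three edges, the \emph{rungs}. It is a 4-loop graph with six vertices and nine edges. Theorem~\ref{thm:main} will be deduced from the following result.

\begin{Thm}\label{thm:prism}
There is a graph $J_0=\Pi(\mathbf h)$ with an odd number $h\le4p^3+1$ of legs such that $J_0(\delta+\lambda c)$ is a nonzero constant, independent of $\lambda$.
\end{Thm}

We first find a single flow on which $P_\Pi$ is nonzero. We then choose the numbers $h_e$ so that the sum \eqref{eq:flows} does not cancel. The parity of $h$ will be forced by \eqref{eq:parity}.

\subsection{The weight of a triangle}

Indices in this subsection are taken modulo $3$. Let $f_1,f_2,f_3$ and $l_1,l_2,l_3$ be nonzero elements of $\Lambda$ with $l_{i+1}=l_i+f_i$, so that $f_1+f_2+f_3=0$. These are the weights of a flow near a triangle, whose $i$-th vertex has half-edges of weights $f_i$, $l_i$ and $-l_{i+1}$. Insert vectors $u_i$, with $u_i\cdot f_i=0$, at the three outer half-edges. Up to a sign that depends only on the cyclic orders, contracting the triangle gives
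\[
 \tau(u_1,u_2,u_3)=\tr\bigl(\ad(u_3e^{f_3})\ad(u_2e^{f_2})\ad(u_1e^{f_1})\bigm|L_{l_1}\bigr).
\]

\begin{Lem}\label{lem:triangle}
Put $\alpha_i=u_i\cdot l_i$ and $s_i=u_i\cdot f_{i+1}$. Then
\[
 \tau(u_1,u_2,u_3)=2\alpha_1\alpha_2\alpha_3-\alpha_1s_2s_3-s_1\alpha_2s_3-s_1s_2\alpha_3-s_1s_2s_3.
\]
\end{Lem}

\begin{proof}
By \eqref{eq:bracket}, the map $\ad(u_ie^{f_i}):L_{l_i}\to L_{l_{i+1}}$ is the restriction of the endomorphism
\[
 M_iv=\alpha_iv-(v\cdot f_i)u_i
\]
of $k^3$. We have $(M_iv)\cdot l_{i+1}=\alpha_i\,(v\cdot l_i)$. Hence $M_3M_2M_1$ acts on the line $k^3/l_1^\perp$ by $\alpha_1\alpha_2\alpha_3$, and
\[
 \tau=\tr(M_3M_2M_1)-\alpha_1\alpha_2\alpha_3.
\]
Expand the product. Since $u_i\cdot f_i=0$, we get
\[
 \tr(M_3M_2M_1)=3\alpha_1\alpha_2\alpha_3+\sum_i\alpha_{i-1}(u_i\cdot f_{i+1})(u_{i+1}\cdot f_i)-(u_1\cdot f_2)(u_2\cdot f_3)(u_3\cdot f_1).
\]
Finally $u_{i+1}\cdot f_i=-s_{i+1}$, because $f_1+f_2+f_3=0$.
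\end{proof}

\subsection{The weight of the prism}

\begin{Lem}\label{lem:four}
There is a flow $f$ on $\Pi$ with $P_\Pi(f)=\pm4$.
\end{Lem}

\begin{proof}
Put $\nu=(0,0,1)$ and
\begin{align*}
 f_1&=(1,0,0),& f_2&=(0,1,0),& f_3&=(-1,-1,0),\\
 r_1&=(0,1,0),& r_2&=(-1,0,0),& r_3&=(1,-1,0).
\end{align*}
Then $r_i\times\nu=f_i$ and $r_i\cdot f_{i+1}=1$. Give the $i$-th rung the weight $f_i$ at the first triangle and $-f_i$ at the second. By \eqref{eq:tf} this rung carries the tensor
\[
 r_i\otimes\nu-\nu\otimes r_i,
\]
whose first factor goes to the first triangle.

On the first triangle take $l_1=(0,1,0)$, $l_2=(1,1,0)$ and $l_3=(1,2,0)$. If some $u_i$ equals $\nu$, then $\alpha_i=s_i=0$, and $\tau=0$ by Lemma~\ref{lem:triangle}. If $u_i=r_i$ for all $i$, then $(\alpha_1,\alpha_2,\alpha_3)=(1,-1,-1)$ and $s_1=s_2=s_3=1$, so
\[
 \tau=2-(1-1-1)-1=2.
\]

Thus only the term $r_i\otimes\nu$ of each rung contributes, and the second triangle receives the vectors $(\nu,\nu,\nu)$. On that triangle take the weights $\nu$, $\nu-f_1$ and $\nu-f_1-f_2$, which have third coordinate $1$. There all $\alpha_i$ equal $1$ and all $s_i$ equal $0$, so again $\tau=2$. All the weights used are nonzero in $\Lambda$. Therefore $P_\Pi(f)=\pm2\cdot2$.
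\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prism}]
Choose a spanning tree $T$ of $\Pi$, and put $h_e=1$ for its five edges. Let $e_1,\dots,e_4$ be the remaining edges. The coordinates $z_i=\zeta(f_{e_i})$ identify $H_1(\Pi;\Lambda)$ with $\F_q^4$. Consider the function
\[
 G(z)=P_\Pi(f)\prod_{e\in T}\zeta(f_e).
\]
It vanishes outside $(\F_q^\times)^4$. It is nonzero at the flow of Lemma~\ref{lem:four}, because $p$ is odd and $\zeta$ is injective.

The monomials $z_1^{h_1}\cdots z_4^{h_4}$ with $1\le h_i\le q-1$ are the characters of the group $(\F_q^\times)^4$, whose order is prime to $p$. So they form a basis of the $k$-valued functions on that group. Hence for one of them
\[
 \sum_zG(z)\,z_1^{h_1}z_2^{h_2}z_3^{h_3}z_4^{h_4}\ne0.
\]
Put $h_{e_i}=h_i$. By Proposition~\ref{prop:flows}, this sum is $\pm\Pi(\mathbf h)(\delta+\lambda c)$ for every $\lambda$.

The number of legs is $h=5+h_1+\dots+h_4\le4q+1$. By \eqref{eq:parity}, the substitution $f\mapsto-f$ multiplies the sum by $(-1)^{9+h}$. The sum is nonzero, so $h$ is odd.
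\end{proof}

\subsection{Main evaluation}\label{ss:main}

The graph $J_0$ has order $N_0=h+3\le4p^3+4$. Since $\pair{\delta}{\delta}=0$, Proposition~\ref{prop:criterion} already gives
\[
 [J_0]\ne[J_0]^*\quad\text{in }\calA_{N_0}\otimes\F_p.
\]
For $p=3$ this shows that some chord diagram with at most $112$ chords is not reversible. To reach the higher orders we multiply $J_0$ by wheels, and we separate the products by the usual $\mathfrak{gl}_m$ weight system (cf.\ \cite{CDM}).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $N\ge N_0+2$ write $N=N_0+3\epsilon+2M$ with $\epsilon\in\{0,1\}$ and $M\ge0$. Let $\omega_{2i}$ be the wheel with $2i$ legs, which has order $2i$. Let $\omega'$ be $\omega_2$ with a bigon inserted in an edge of its cycle. It has two legs and order $3$. For each partition $\mu=(i_1,\dots,i_r)$ of $M$ into parts prime to $p$, put
\[
 J_\mu=J_0\sqcup(\omega')^{\sqcup\epsilon}\sqcup\omega_{2i_1}\sqcup\dots\sqcup\omega_{2i_r}.
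\]
These graphs have order $N$ and the same odd number $h+2\epsilon+2M$ of legs.

Take $m\ge2M+2$ prime to $p$, and let $\g=\g_p\oplus\mathfrak{gl}_m(k)$, with the trace form on the second summand. For $Y=\mathrm{diag}(y_1,\dots,y_m)$ put $\sigma_r=\sum_ay_a^r$ and
\[
 X=\bigl(\delta-\tfrac12\sigma_2\,c,\ Y\bigr),\qquad\text{so that }\pair{X}{X}=0.
\]
We compute the values at $X$ of the components of $J_\mu$, as polynomials in $y_1,\dots,y_m$. In each case $\g_p$ contributes a constant, because $c$ is central.

The map $Z\mapsto-Z^{\mathsf T}$ is an isometric automorphism of $\mathfrak{gl}_m$ taking $Y$ to $-Y$. As $h$ is odd, $J_0(Y)=0$. So $J_0(X)$ is a nonzero constant, by Theorem~\ref{thm:prism}.

Next,
\[
 \pm\omega_{2i}(Y)=\sum_{a,b}(y_a-y_b)^{2i}=2m\,\sigma_{2i}+(\text{a polynomial in }\sigma_1,\dots,\sigma_{2i-1}).
\]
The power sums $\sigma_r$ with $r\le m$ and $p\nmid r$ are algebraically independent, since their differentials are linearly independent. The others are determined by $\sigma_{pr}=\sigma_r^p$. Hence the polynomials $\omega_{2i}(X)$ with $i\le M$ and $p\nmid i$ are algebraically independent.

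Finally, a bigon acts on $\mathfrak{sl}_m$ by $\pm2m$. So $\omega'(Y)=\pm2m\,\omega_2(Y)$ is not constant, and $\omega'(X)\ne0$.

It follows that the polynomials $J_\mu(X)$ are linearly independent. By Proposition~\ref{prop:criterion}, so are the elements $x_\mu=[J_\mu]-[J_\mu]^*$ of $\calA_N\otimes\F_p$, and they satisfy $x_\mu^*=-x_\mu$. There is at least one partition $\mu$. Therefore some chord diagram $D$ occurring in $[J_\mu]$ differs from $D^*$ in $\calA_N\otimes\F_p$, and a linear functional $w$ separates the two.

By Glaisher's theorem, the partitions of $M$ into parts prime to $p$ are as numerous as those in which each part occurs fewer than $p$ times. The latter include the partitions into distinct parts, whose number grows exponentially in $\sqrt M$. This gives the bound on the dimension.
\end{proof}

\subsection{Knot invariants}\label{ss:knots}

An invariant $v$ of order at most $N$ determines a weight system $w_v$. The value $w_v(D)$ is the alternating sum of $v$ over the resolutions of a singular knot with chord diagram $D$. Kontsevich's theorem \cite{Ko,BN} states that every weight system $\calA_N\to\Q$ is of the form $w_v$.

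\begin{proof}[Proof of Corollary~\ref{cor:knots}]
Reversing a singular knot replaces $D$ by $D^*$ and preserves the signs of all crossings. So if $w_v(D)\ne w_v(D^*)$, then $v$ distinguishes one of the resolutions from its reverse. Applied to the weight system $w$ of Theorem~\ref{thm:main}, this proves (2).

For (1), take $D$ as in Theorem~\ref{thm:main}. If $D\ne D^*$ in $\calA_N\otimes\Q$, then Kontsevich's theorem and the preceding observation give the first alternative. Otherwise $D-D^*$ has finite order in $\calA_N$. It is nonzero in $\calA_N\otimes\F_p$, so its order is divisible by $p$.
\end{proof}

\begin{Rem}
Suppose that rational finite type invariants do not detect orientation. Then all the elements $x_\mu$ come from torsion. So the torsion subgroup of $\calA_N$ has $p$-rank at least $\exp(\gamma\sqrt N)$ for large $N$.\qed
\end{Rem}

\subsection{Resolved cycles}\label{ss:cycles}

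Let $n\ge5$ be odd. Take an immersed long knot in $\R^n$ whose only singularities are $N$ transverse double points, with chord diagram $D$. At each double point, move the second branch slightly in a direction normal to both tangent vectors $v_1,v_2$. Orient this normal space so that, preceded by $v_1$ and $v_2$, it gives the orientation of $\R^n$. Varying the directions, we obtain the cycle
\[
 c(D):(S^{n-3})^{N}\longrightarrow\knots.
\]

The \emph{reversal} of a long knot $\varphi$ is $x\mapsto R\varphi(-x)$, where $R$ is the rotation by $\pi$ in the first two coordinates. It takes the class of $c(D)$ to that of $c(D^*)$. Indeed, exchanging the roles of the two branches reverses the orientation of the normal space, and it also applies the antipodal map of $S^{n-3}$, which has degree $-1$. The order of the even dimensional factors is irrelevant.

We use Vassiliev's spectral sequence \cite{V} (see also \cite{T}), which converges to $H^*(\knots;\F_p)$ and has the following properties.
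\begin{itemize}
\item The part of order $i$ of its first page lies in total degrees between $i(n-3)$ and $i(n-2)$. The differentials lower the order.
\item For odd $n$, the part of order $i$ and degree $i(n-3)$ is $\mathrm{Hom}(\calA_i,\F_p)$. A class of this order and degree takes on $c(D)$ the value of its weight system on $D$.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:emb}]
Since $n\ge N+3$, the parts of order less than $N$ lie in degrees at most $(N-1)(n-2)<N(n-3)$. So every differential vanishes on $\mathrm{Hom}(\calA_N,\F_p)$. The parts of order greater than $N$ lie in degrees above $N(n-3)$, so no differential hits this group. Hence the weight system $w$ of Theorem~\ref{thm:main} is that of a cohomology class. This class takes different values on $c(D)$ and $c(D^*)$.
\end{proof}

\section{The groups $\calB^g_h$}\label{sec:B}

In this section we prove Proposition~\ref{prop:B}. We work over $\Z[\frac12]$.

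\subsection{Cores and polynomials}

We recall a standard presentation (cf.\ \cite{MO}). Let $J$ be a $g$-loop graph with $g\ge2$. Prune all hanging trees and erase the resulting bivalent vertices. What remains is a trivalent graph $\Gamma$, the \emph{core} of $J$.

If a pruned tree has at least two legs, then two legs meet at a vertex, and $2J=0$ by AS. Otherwise $J$ is $\Gamma$ with legs attached to its edges. It then determines a monomial $\phi\in\Sym^hH^1(\Gamma;\Z)$. A leg on an edge $e$ contributes the linear form $f\mapsto\pm f_e$, with the sign given by the cyclic order at its foot.

An IHX relation is the sum of the three resolutions of a four-valent vertex. Sort these relations by the number of half-edges at that vertex which do not lead into a hanging tree.
\begin{itemize}
\item If the number is four, we get an IHX relation among cores. Their first cohomology groups are identified by contracting the middle edge.
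\item If it is three, we get the conservation law of flows at a vertex.
\item If it is two, we get that adjacent legs on an edge commute.
\item If it is one, all three terms are zero.
\end{itemize}
The relation is also trivial whenever one of the trees already present has two or more legs. Thus $\calB^g_h\otimes\Z[\frac12]$ is generated by symbols $(\Gamma,\phi)$ that are linear in $\phi$, subject only to isomorphism, AS and IHX for $\Gamma$.

\subsection{At most two loops}

Let $h$ be odd. A tree with at least three legs has two legs that meet at a vertex. A wheel with $h$ legs equals $(-1)^h$ times itself, by reflection. This settles $g\le1$.

For $g=2$ the core is the theta graph or the dumbbell. Exchange the two vertices of the former, or turn over both loops of the latter. This automorphism changes an even number of cyclic orders and acts on $H^1$ by $-1$. So $(\Gamma,\phi)=(-1)^h(\Gamma,\phi)$, and $(\Gamma,\phi)=0$.

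\subsection{Three loops}

Let $K$ be the complete graph on four vertices, with the cyclic orders given by an embedding as the edges of a tetrahedron. A rotation of the tetrahedron preserves all four cyclic orders, and a reflection changes all four. The group $H_1(K;\Z)$ is generated by the boundaries of the four faces, with sum zero, and every automorphism has determinant $1$ on it.

Fix a basis of $H_1(K;\Z)$. A flow $f\in H_1(K;\Lambda)$ is then a $3\times3$ matrix over $\F_p$, and $\zeta(f)$ is an element of $H_1(K;\F_q)$. Define
\begin{equation}\label{eq:w3}
 w_3(K,\phi)=\sum_{f\in H_1(K;\Lambda)}\det(f)\,\phi(\zeta(f))\in\F_q.
\end{equation}
For $A\in GL(H_1(K;\Z))$, a change of variable gives
\begin{equation}\label{eq:equiv}
 w_3(K,\phi\circ A)=\det(A)\,w_3(K,\phi).
\end{equation}
So \eqref{eq:w3} is invariant under the automorphisms of $K$, and it extends by AS to all choices of cyclic orders. Put $w_3(\Gamma,\phi)=0$ if the underlying graph of $\Gamma$ is not $K$.

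\begin{Lem}
The function $w_3$ satisfies the IHX relation. Hence it defines a homomorphism $\calB^3_h\to\F_q$.
\end{Lem}

\begin{proof}
We need only consider the graph $K_0$ obtained by contracting an edge of $K$. Its four-valent vertex is joined to a vertex $a$ by edges $a_1,a_2$, and to a vertex $b$ by edges $b_1,b_2$. There is one more edge, from $a$ to $b$. In Lie notation the relation is
\[
 \pair{[a_1,a_2]}{[b_1,b_2]}+\pair{[a_2,b_1]}{[a_1,b_2]}+\pair{[b_1,a_1]}{[a_2,b_2]}=0.
\]
The first graph has double edges, so $w_3$ vanishes on it. The other two are copies of $K$.

Let $A$ be the automorphism of $K_0$ that exchanges $b_1$ and $b_2$. It changes the second expression into minus the third, and it reverses the cyclic order at $b$. Therefore the third term with the polynomial $\phi$ equals the second term with the polynomial $\phi\circ A$. On $H_1(K_0;\Z)$ the map $A$ is a reflection, with determinant $-1$. By \eqref{eq:equiv}, the two values of $w_3$ cancel.
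\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:B}]
It remains to treat $g=3$. Use the coordinates $z_i=\zeta(f_{e_i})$ given by the three edges outside a spanning tree of $K$. The function $\det(f)$ is nonzero and vanishes outside $(\F_q^\times)^3$. As in the proof of Theorem~\ref{thm:prism}, there is a monomial $\phi=z_1^{h_1}z_2^{h_2}z_3^{h_3}$ with $w_3(K,\phi)\ne0$. Its degree $h$ is odd, by \eqref{eq:equiv} with $A=-1$. Adding a multiple of $q-1$ to $h_1$ does not change the value. So $\calB^3_h\otimes\F_p\ne0$ for infinitely many odd $h$.

On the other hand, Moskovich and Ohtsuki \cite{MO} proved that $\calB^3_h\otimes\Q=0$ for odd $h$. Being finitely generated, $\calB^3_h$ is then a finite group. For the above values of $h$ its order is divisible by $p$.
\end{proof}

\end{document}
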